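\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\cnx}{div}
\DeclareMathOperator{\pv}{pv}
\DeclareMathOperator{\RE}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}
\title{On the Cauchy problem for the Muskat equation with cusped initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-phase Muskat equation for initial interfaces with a cusp $|x|^\gamma$, which lie far below the critical regularity. For $\gamma<1/2$ parabolic smoothing fails: every weak solution which is a graph keeps the singularity for a positive time. Such a solution can exist only if the shear vanishes at the tip. For even data of any size we prove local existence and uniqueness in a class of cusped interfaces, and we show that this theorem is false at $\gamma=1/2$.
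\end{abstract}

\maketitle

\section{Introduction}

The Muskat equation governs the interface between two fluids in a porous medium. It is parabolic when the heavier fluid lies below, but its diffusion coefficient $(1+f_x^2)^{-1}$ vanishes where the slope is infinite. Alazard and Nguyen \cite{AN1} were the first to solve the Cauchy problem for data with unbounded slope. In their theorem, and in its endpoint version \cite{AN2}, the slope diverges slowly enough for the diffusion to prevail, and the solution gains regularity at once.

This paper concerns data for which the degeneracy prevails. The main conclusion is that a sufficiently sharp cusp is transported by the flow and is not smoothed, although the heavier fluid lies below everywhere.

\subsection{The Muskat equation}
The heavier fluid occupies the set $\Omega(t)=\{(x,y)\in\R^2: y<f(t,x)\}$. The viscosities are equal and the density jump is normalized to $2$. Let $\chi$ be the indicator function of $\Omega$, and let $\mu=-\partial_y\chi$ be the image of $dx$ under $x\mapsto(x,f(x))$. Darcy's law and incompressibility give the velocity
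\[
v=W+(1-2\chi)e_2,\qquad W(z)=\frac1\pi\pv\int\frac{z'-z}{|z'-z|^2}\,d\mu(z'),
\]
where the principal value is taken at infinity. The field $W$ is locally integrable whenever $f$ is bounded. The conservation of mass reads
\begin{equation}\label{mass}
\partial_t\chi+\cnx\big(\chi(W-e_2)\big)=0 .
\end{equation}
Wherever $f$ is smooth, \eqref{mass} is equivalent to the equation of C\'ordoba and Gancedo \cite{CG},
\begin{equation}\label{muskat}
\partial_tf=\frac1\pi\,\partial_x\pv\int_\R\arctan\Big(\frac{f(t,x)-f(t,x-\alpha)}{\alpha}\Big)d\alpha .
\end{equation}
It is invariant under $f\mapsto-f$ and $f\mapsto\lambda^{-1}f(\lambda t,\lambda x)$, so that $\dot H^{3/2}$ and $\dot W^{1,\infty}$ are critical.

The Cauchy problem is now solved in several critical spaces: $H^{3/2}$ \cite{AN2}, $C^1$ \cite{CNX}, $B^{1+1/p}_{p,1}$ \cite{AMW}, and classes of Lipschitz data with conditions on the slope \cite{DLL,Cam,XCCHN}. Small corners move and are smoothed instantly \cite{GGHP}. Large smooth graphs can overturn \cite{CCFGL}, and singularities can form at a contact with a wall \cite{Z}.

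Persistent singularities are known for other models. For the one-phase problem, acute corners and cusps have a waiting time: see King, Lacey and V\'azquez \cite{KLV}, Alazard and Koch \cite{AK}, and Agrawal, Patel and Wu \cite{APW}. The last paper is the closest to this one. It proves well-posedness and rigidity of the tip, and it points out that nothing was known about cusps for two fluids. Bazaliy and Vasylyeva \cite{BV} obtained a waiting time for corners in a two-phase Hele-Shaw flow without gravity, in a bounded domain. To our knowledge, no singularity of \eqref{muskat} was known to persist.

\subsection{Thin points and cusp spaces}
The first two theorems use a notion of solution which requires no regularity.

\begin{definition}
A \emph{graph solution} on an interval $I$ is a function $f\in L^\infty(I\times\R)\cap C^0(I;L^1_{loc}(\R))$ such that \eqref{mass} holds in the sense of distributions.
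\end{definition}

A \emph{Dini modulus} is a continuous nondecreasing function $\omega\colon(0,\infty)\to(0,1]$ such that $\omega(2r)\le C\omega(r)$ and $\int_0^1\omega(r)\,dr/r<\infty$.

\begin{definition}
A point $z_0\in\R^2$ is \emph{$\omega$-thin} for $f$, with constant $C_0$, if
\[
C_0^{-1}r^3\omega(r)\le|\Omega\cap B(z_0,r)|\le C_0r^3\omega(r)\qquad\text{for }0<r\le1 .
\]
\end{definition}

If $f(0)-f(x)\approx|x|^\gamma$ near $0$ with $\gamma<1/2$, then $(0,f(0))$ is thin, with $\omega(r)=\min(1,r^{1/\gamma-2})$. If $f$ is locally $C^{1/2}$, then $|\Omega\cap B(z_0,r)|\gtrsim r^3$ at each point of $\overline\Omega$, so $f$ has no thin point. This applies in particular to $f\in H^1_{loc}$.

For the existence theorem we set
\[
Y=x\partial_x,\qquad w_p(x)=x^p(1+x)^{-1-p}\quad(x>0).
\]

\begin{definition}
For $0<\gamma<1$, the Fr\'echet space $X^\gamma$ consists of the even continuous functions $f$ which are smooth for $x\ne0$, tend to $0$ at infinity, and satisfy $\sup_{x>0}w_\gamma^{-1}|Y^jf|<\infty$ for all $j\ge1$. We say that $f\in X^\gamma$ \emph{has a cusp} if $\liminf_{x\to0^+}x^{-\gamma}|Yf|>0$.
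\end{definition}

The model is $(1-|x|^\gamma)e^{-x^2}$. It belongs to $H^s$ only for $s<\gamma+1/2$.

\subsection{Main results}
The first result needs no symmetry and holds in both directions of time.

\begin{theorem}[persistence]\label{T1}
Let $f$ be a graph solution on an interval $I\ni0$, and let $z_0$ be $\omega$-thin for $f(0)$ with constant $C_0$. There are $T,C_1>0$, depending only on $\omega$ and $C_0$, and a Lipschitz curve $z(t)$ with $z(0)=z_0$, such that $z(t)$ is $\omega$-thin for $f(t)$ with constant $C_1$ for all $t\in I\cap[-T,T]$.
\end{theorem}

\begin{corollary}
No graph solution whose datum has a thin point belongs to $C^{1/2}_{loc}$ or $H^1_{loc}$ at any small positive time. A graph solution which belongs to $C^{1/2}_{loc}$ for $t<t_0$ has no thin point at time $t_0$.
\end{corollary}

A cusp which persists must also stay vertical. This is an obstruction to solvability.

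\begin{theorem}[a necessary condition]\label{T2}
Let $f_0\in L^\infty(\R)$ satisfy $f_0(0)-f_0(x)\approx|x|^\gamma$ near $0$, with $0<\gamma<1/2$. If there is a graph solution on some interval $[0,T]$ with datum $f_0$, then
\begin{equation}\label{shear}
\int_\R\frac{x\,(f_0(x)-f_0(0))}{\big(x^2+(f_0(x)-f_0(0))^2\big)^2}\,dx=0 .
\end{equation}
\end{theorem}

For large $x>0$ the integrand is strictly increasing in $f_0(x)$. Hence an arbitrarily small smooth bump, placed far from the cusp, destroys \eqref{shear} and leaves no graph solution at all. The proof gives the same condition at all small times, so it is natural to impose it through a symmetry. The next theorem is the main result.

\begin{theorem}[local existence and uniqueness]\label{T3}
Let $0<\gamma<1/2$ and let $f_0\in X^\gamma$ have a cusp. There is $T>0$ and a unique function
\[
f\in C^\infty([0,T];X^\gamma)
\]
which has a cusp at each time, equals $f_0$ at $t=0$, and solves \eqref{muskat} for $x\neq0$. This function is a graph solution.
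\end{theorem}

\begin{remark}\label{R:amp}
If $f_0(0)-f_0(x)\sim c_0|x|^\gamma$ with $c_0>0$, then for small times $f(t,0)-f(t,x)\sim c(t)|x|^\gamma$, where
\[
\frac{\dot c}{c}=\frac{1+\gamma}{\pi}\int_\R\frac{D^2-x^2}{(x^2+D^2)^2}\,dx,\qquad D=f(t,x)-f(t,0).
\]
This is proved in \S\ref{S:shear}. The integrand is positive near $0$, so the flow induced by the cusp itself sharpens it.
\end{remark}

The range of exponents cannot be enlarged to include $1/2$.

\begin{theorem}[sharpness]\label{T4}
Let $1/2\le\gamma<1$, $\gamma\neq2/3$, and $T,R>0$. There is no classical solution of \eqref{muskat} on $[0,T]\times\{x\ne0\}$ which is bounded in $X^\gamma$, satisfies $|Yf|\ge x^\gamma/R$ for $0<x\le1/R$, and is such that $\lim_{x\to0^+}x^{-\gamma}Yf(t,x)$ exists for each $t$. For $\gamma=1/2$ the last condition can be dropped.
\end{theorem}

We do not determine what becomes of cusps with $\gamma\ge1/2$, and we do not prove uniqueness among all graph solutions. Nor do these results decide whether a smooth solution can break down while its slope stays bounded (see \cite{CGSV}).

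\subsection{Strategy of the proof and plan of the paper}
The exponent $1/2$ comes from the integral $\int|z'-z_0|^{-2}d\mu(z')$, which bounds the velocity gradient at the tip. A related fact underlies Danchin's work on cusps of vortex patches \cite{Dan}. For a graph, $\mu$ is controlled by the area of $\Omega$. This gives a closed inequality for the area at all scales, from which Theorems \ref{T1} and \ref{T2} follow.

The difficulty in Theorem \ref{T3} is seen on a formal computation, which is not used in the proofs. Write the cusp as $|x|<w(y)$, where $y$ is the depth below the tip. In the frame of the tip, the linearized equation has leading symbol
\[
i\xi\big(1-e^{-2w(y)|\xi|}\big).
\]
It is dispersive, of second order when $w|\xi|\ll1$, and it degenerates at the tip. Waves travel towards the tip and their frequency grows. In other degenerate dispersive equations this mechanism causes ill-posedness in Sobolev spaces \cite{JO} and calls for adapted norms \cite{GHM}.

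We use three ingredients. The first is an $L^2$ estimate, based on a pointwise inequality: the damping on each side of the cusp dominates the interaction between the two sides. The second is that the commutators of the linearized operator with $\partial_t$ and $Y$ are controlled by the operator itself, and hence by $\partial_t$. The use of time derivatives to control a degenerate operator is borrowed from work on the physical vacuum \cite{CS}. The third is that, up to a transport term, the operator gains a power of $x$ at the cost of two derivatives. This recovers the pointwise behavior at the tip, and the Nash--Moser theorem absorbs the loss.

Section \ref{S2} contains the estimates, and Section \ref{S3} the proofs of the theorems.

\subsection*{Notations}
We write $A\les B$ for $A\le CB$, and $A\approx B$ for $A\les B\les A$. The symbol $\sim$ denotes asymptotic equivalence. A prime always denotes evaluation at the point $x'$, never a derivative. We identify $\R^2$ with $\mathbb C$ and set $B_r=B(0,r)$.

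\section{The nonlinearity near a cusp}\label{S2}

\subsection{The velocity near a thin point}
For $\rho\ge0$ set
\[
W_\rho(z)=\frac1\pi\pv\int\frac{z'-z}{\max(|z'-z|,\rho)^2}\,d\mu(z').
\]

\begin{lemma}\label{L:thin}
Let $\omega$ be a Dini modulus, $f\in L^\infty(\R)$, $Q\ge1$ and $0\le\rho\le1$. Assume that $|\Omega\cap B_R|\le QR^3\omega(R)$ for all $R>\rho$. Then $|W_\rho(0)|\les Q+\|f\|_{L^\infty}$ and, for $r>0$ with $\rho\le r\le1$,
\begin{equation}\label{thin1}
|W_r(0)-W_\rho(0)|\les Qr\omega(r),\qquad
\int_{\Omega\cap B_{2r}}|W(z)-W_\rho(0)|\,dz\les Q^2r^4\omega(r).
\end{equation}
If $\rho=0$, the integral
\[
\cS=\frac1\pi\int\frac{2z'\otimes z'-|z'|^2\mathrm{Id}}{|z'|^4}\,d\mu(z')
\]
converges absolutely and, as $r\to0$,
\begin{equation}\label{thin2}
\int_{\Omega\cap B_{2r}}|W(z)-W_0(0)-\cS z|\,dz=o\big(r^4\omega(r)\big).
\end{equation}
The implicit constants depend only on $\omega$. The rates of convergence depend only on $\omega$ and $Q$.
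\end{lemma}

\begin{proof}
Let $E_R$ be the projection of $B_R\cap\{y\le f(x)\}$ on the $x$-axis. Above each point of $E_R$, the set $\Omega\cap B_{2R}$ contains a vertical segment of length $R$. Hence
\[
\mu(B_R)\le|E_R|\les\min\big(QR^2\omega(R),R\big)\qquad(R\ge\rho).
\]
Summing over dyadic annuli gives
\begin{equation}\label{thin3}
\int_{|z'|>\rho}\frac{d\mu}{|z'|^2}\les Q,\qquad\int_{B_{4r}}\frac{d\mu}{\max(|z'|,\rho)}\les Qr\omega(r).
\end{equation}
This proves the first bound in \eqref{thin1}. It also bounds $W_\rho(0)$, because on the graph $z'/|z'|^2=e_1/x'+O(\|f\|_{L^\infty}x'^{-2})$ for $|x'|\ge1$.

Let $z\in B_{2r}$. By \eqref{thin3}, the region $|z'|\ge4r$ contributes $O(Qr)$ to $W(z)-W_\rho(0)$, and the region $|z'|<4r$ contributes $O(Qr\omega(r))$ to $W_\rho(0)$. These terms are integrated over a set of area $O(Qr^3\omega(r))$. The remaining term is at most
\begin{align*}
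\int_{B_{4r}}\int_{\Omega\cap B_{2r}}\frac{dz\,d\mu(z')}{|z-z'|}
&\les\mu(B_{4r})\sup_{x'}\int_{E_{2r}}\log\Big(2+\frac r{|x-x'|}\Big)dx\\
&\les Q^2r^4\omega(r)^2\log\Big(2+\frac1{r\omega(r)}\Big).
\end{align*}
Since $\omega(r)\log(1/r)\le2\int_r^{\sqrt r}\omega(R)\,dR/R\to0$, this is $Q^2o(r^4\omega(r))$. Thus \eqref{thin1} holds.

For \eqref{thin2}, expand the kernel to first order in the region $|z'|\ge4r$. After subtracting $\cS z$, the term $O(Qr)$ is replaced by $Cr\int\min(1,r/|z'|)\,|z'|^{-2}d\mu$. This is $o(r)$ by the Dini condition.
\end{proof}

\subsection{Decomposition of the linearized operator}\label{S:dec}
In the rest of this section $0<\gamma<1/2$, and even functions are viewed as functions of $x>0$. The right-hand side of \eqref{muskat} is $\cM(f)=\partial_x\psi$, where
\begin{equation}\label{psi}
\psi(x)=\frac1\pi\int_0^\infty\Big(\arctan\frac{f-f'}{x-x'}+\arctan\frac{f-f'}{x+x'}\Big)dx'.
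\end{equation}
With $z=x+if(x)$, the derivative of $\cM$ at $f$ is
\[
L\eta=L_f\eta=\frac1\pi\,\partial_x\int_0^\infty k\,(\eta-\eta')\,dx',\qquad k=\RE\Big(\frac1{z-z'}+\frac1{z+\overline{z'}}\Big).
\]

Let $\Gamma=(\partial_t,Y)$. For functions on $[0,T_0]\times(0,\infty)$ and a weight $w$, set
\[
|u|_{n,w}=\sum_{|\alpha|\le n}\sup w^{-1}|\Gamma^\alpha u|,\qquad\|f\|_n=|Yf|_{n,w_\gamma}.
\]
The norms $\|\cdot\|_n$ define the topology of $C^\infty([0,T_0];X^\gamma)$. For the weights used here, $|u|_{n,w}$ is equivalent to the $C^n$ norm of $u/w$ in the variables $t$ and $\sigma=\log x$. The usual interpolation inequalities therefore hold.

Fix $R\ge1$. We call $f\in C^\infty([0,T_0];X^\gamma)$ \emph{admissible} if
\[
\|f\|_4\le R\quad\text{and}\quad|Yf|\ge x^\gamma/R\ \text{ for }x\le1/R .
\]
From now on $f$ is admissible, and constants depend on $\gamma$, $R$, $T_0$ and the number of derivatives. We write $g=\cO(m)$ if
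\[
|\Gamma^\alpha g|\les(1+\|f\|_{|\alpha|+1})\,m\quad\text{for all }\alpha .
\]
By interpolation, such bounds can be multiplied. Moreover $1/g=\cO(1/m)$ if $g=\cO(m)$ and $|g|\gtrsim m$.

Introduce
\[
\ell=x^\gamma+x,\qquad\eps=\frac x\ell,\qquad0<\delta<\min(\gamma,1-2\gamma),\qquad\beta=\frac{\gamma+\delta}{1-\gamma}<1,
\]
with $\delta$ fixed. The assumption $\gamma<1/2$ gives
\begin{equation}\label{gain}
\frac\eps\ell\le\frac{\eps^\beta}\ell\approx w_\delta\le1,\qquad\int_0^\infty\frac{dx}{\ell^2}<\infty,\qquad\int_x^\infty\frac{dx'}{\ell'^3}\les\frac{w_\delta}\ell .
\end{equation}
We also have
\begin{equation}\label{chord}
|z-z'|\approx|\ell-\ell'| .
\end{equation}
Indeed $|z_x|\les\ell_x$. For the lower bound, let $x<x'$. If $x'\le1/R$, then $x'^\gamma-x^\gamma\les|f-f'|$. Otherwise $x'^\gamma-x^\gamma\le x'^{\gamma-1}(x'-x)\les x'-x$.

Write $x'=xe^h$. Let $0\le\vartheta(h)\le1$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
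\[
\kappa=\frac1\pi\vartheta e^hk,\qquad K=\frac{(1-\vartheta)k}{\pi x}.
\]
We regard $\kappa$ as a function of $(t,x,h)$ and $K$ as a function of $(t,x,x')$. Then
\begin{equation}\label{dec}
L=N+bY+F,
\end{equation}
where
\[
N\eta=(1+Y)\!\int\kappa\,(\eta-\eta')\,dh,\quad b=\int K\,dx',\quad F\eta=\int(K+YK)(\eta-\eta')\,dx'.
\]

\begin{lemma}\label{L:ker}
There holds $\kappa=\cO(w_\delta|h|^{-1-\beta})$ and $b=\cO(1)$. Moreover
\[
K=\cO\big((\ell+\ell')^{-2}\big),\qquad YK=\cO\big(\ell\,(\ell+\ell')^{-3}\big),
\]
and in these two bounds $\Gamma$ may also include $x'\partial_{x'}$.
\end{lemma}

\begin{proof}
For $|h|\le2$ write $f'-f=\ell ha$, where $a=\ell^{-1}\int_0^1Yf(xe^{sh})\,ds$. Then $a$ and $\partial_ha$ are $\cO(1)$, and $\eps^2+a^2\approx1$ by \eqref{chord}. We have $\kappa=\kappa_++\kappa_-$ with
\begin{equation}\label{kappa}
\kappa_\pm=\frac{\vartheta}{\pi\ell}\,\frac{\eps e^h(1\pm e^h)}{\eps^2(1\pm e^h)^2+h^2a^2}.
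\end{equation}
The two denominators are comparable to $\eps^2+h^2$ and to $h^2$, and they are $\cO$ of the same quantities. Thus
\[
\kappa_+=\cO\Big(\frac{\eps}{\ell(\eps^2+h^2)}\Big),\qquad\kappa_-=\cO\Big(\frac\eps{\ell|h|}\Big).
\]
Both majorants are $\les\eps^\beta\ell^{-1}|h|^{-1-\beta}$. Next,
\[
K=\frac2\pi(1-\vartheta)\,\frac{x^2-x'^2+(f-f')^2}{|z-z'|^2\,|z+\overline{z'}|^2},
\]
and $|z+\overline{z'}|\ge|z-z'|\gtrsim\ell+\ell'$ for $|h|\ge1$. The quantities $x$, $x'$ and $f-f'$ are $\cO(\ell+\ell')$, and their images under $Y$ are $\cO(\ell)$. Derivatives of $\vartheta$ are supported where $\ell\approx\ell'$. This gives the bounds on $K$, and \eqref{gain} gives the bound on $b$.
\end{proof}

\subsection{Nonlinear estimates}
The next lemma is the gain of a power of $x$. Set $\tilde w_p=(1+x)w_p$.

\begin{lemma}\label{L:gain}
With $u=Y\eta$, there holds
\[
YL\eta=bYu+(b+2Yb)u+Gu,
\]
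where, for $-1<p\le\gamma$ and $p_+=\min(p+\delta/2,\gamma)$,
\[
|Gu|_{n,w_{p_+}}\les|u|_{n+2,\tilde w_p}+\|f\|_{n+3}\,|u|_{0,\tilde w_p}.
\]
\end{lemma}

\begin{proof}
The identity follows from \eqref{dec}, with
\[
Gu=YN\eta+\int(YK+Y^2K)(\eta-\eta')\,dx',\qquad\eta'-\eta=\int_x^{x'}u(s)\frac{ds}s .
\]
Write both integrals in the variable $h$ and differentiate at fixed $h$. By Lemma \ref{L:ker} and interpolation, it suffices to estimate the integrals obtained by replacing the kernels by their majorants and $u$ by $\tilde w_p$. The first is $\les w_\delta\tilde w_p\int_{-2}^2|h|^{-\beta}dh\les w_{p+\delta}$. By Fubini's theorem and \eqref{gain}, the second is at most a constant times
\[
\frac1{\ell^2}\int_0^x\tilde w_p(s)\,ds+\ell\int_x^\infty\frac{w_{p+\delta}(s)}{\ell(s)}\frac{ds}s .
\]
The first term is $\les w_{p+\delta}$ since $p>-1$. The second is $\les1/x$ for $x\ge1$. For $x\le1$ it is $\les x^\gamma+x^\gamma\int_x^1s^{p+\delta-\gamma-1}ds\les x^{p_+}$.
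\end{proof}

\begin{proposition}\label{P:tame}
If $\eta\in C^\infty([0,T_0];X^\gamma)$, then $\cM(f)$ and $L_f\eta$ belong to the same space, and
\[
\|\cM(f)\|_n\les\|f\|_{n+3},\qquad\|L_f\eta\|_n\les\|\eta\|_{n+2}+\|f\|_{n+3}\|\eta\|_0 .
\]
If $f+\tau\eta$ is admissible for $0\le\tau\le1$, then
\begin{gather}
\cM(f+\eta)-\cM(f)=\int_0^1L_{f+\tau\eta}\,\eta\,d\tau,\label{mean}\\
\|\cM(f+\eta)-\cM(f)-L_f\eta\|_n\les\|\eta\|_{n+3}\|\eta\|_3+\|f\|_{n+3}\|\eta\|_3^2 .\label{quad}
\end{gather}
\end{proposition}

\begin{proof}
By Lemma \ref{L:ker}, $L\eta$ tends to $0$ at infinity. Its estimate is Lemma \ref{L:gain} with $p=\gamma$. Formula \eqref{mean} follows from \eqref{psi} and Fubini's theorem. In the proof of Lemma \ref{L:ker} for $f+\tau\eta$, the derivative $\partial_\tau$ acts as $\partial_t$ does, and it replaces one factor $f$ by $\eta$. Lemma \ref{L:gain} and Taylor's formula then give \eqref{quad}.

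To estimate $\cM(f)$, differentiate the identity $\cM(\lambda^{-1}f(\lambda\,\cdot))=\cM(f)(\lambda\,\cdot)$ at $\lambda=1$. This gives
\[
Y\cM(f)=g,\qquad g:=L_f(Yf-f),\qquad\|g\|_n\les\|f\|_{n+3}.
\]
We claim that $g(t,0)=0$. Let $D=f-f(t,0)$ and $\phi=\arctan(D/x)$. As $x\to0$, only the term $F$ in \eqref{dec} contributes, and dominated convergence gives
\[
g(t,0)=\frac2\pi\int_0^\infty\frac{x^2-D^2}{(x^2+D^2)^2}\,(xD_x-D)\,dx=\frac2\pi\int_0^\infty\cos(2\phi)\,\phi_x\,dx .
\]
This vanishes because $\phi$ goes from $\pm\pi/2$ to $0$. Integrating $Y\partial_t^jg$ from $0$ or from $\infty$, we get $|g|_{n,w_\gamma}\les\|g\|_n$, which is the required bound. In particular $\cM(f)=\psi_x$ has a limit at infinity. This limit is $0$, since $\psi=O(\log x)$ by \eqref{psi}.
\end{proof}

\subsection{Energy and commutator estimates}
Here the time is fixed. Let $\cH^j$ be the space of functions $\eta$ such that $Y^i\eta\in L^2(\eps\,dx)$ for $i\le j$. In the variable $\sigma$ it is a weighted Sobolev space, and $C_c^\infty(0,\infty)$ is dense in it. Let $L^{(\alpha)}$ be the iterated commutator of $L$ with the fields in $\Gamma^\alpha$, with $L^{(0)}=L$.

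\begin{lemma}\label{L:crude}
The operator $F$ and its iterated commutators with $\Gamma$ are bounded on $\cH^0$, and
\[
\|L^{(\alpha)}\eta\|_{\cH^0}\les(1+\|f\|_{|\alpha|+2})\,\|\eta\|_{\cH^1}^{1-\beta}\|\eta\|_{\cH^2}^\beta .
\]
\end{lemma}

\begin{proof}
Commuting with $\Gamma$ amounts to differentiating the kernels at fixed $h$. So Lemma \ref{L:ker} reduces the proof to the case $\alpha=0$. Up to a bounded multiplier, $F$ is a Hilbert--Schmidt operator: since $dx'/\eps'\approx d\ell'$,
\[
\iint\frac{\eps}{\eps'}\frac{dx\,dx'}{(\ell+\ell')^4}\les\int_0^\infty\frac{\eps}{\ell^3}\,dx<\infty .
\]
By Minkowski's inequality,
\[
\|N\eta\|_{\cH^0}\les\int_{-2}^2\min\big(\|\eta\|_{\cH^1},|h|\,\|\eta\|_{\cH^2}\big)\frac{dh}{|h|^{1+\beta}},
\]
which gives the result.
\end{proof}

Let $\theta=\arctan f_x$ and $a_0=Yf/\ell$. Then $\cos\theta=\eps(\eps^2+a_0^2)^{-1/2}\approx\eps$, and both $\cos\theta$ and $Y\theta$ are $\cO(\eps)$. We use on $\cH^0$ the equivalent scalar product
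\[
\langle\eta_1,\eta_2\rangle=\int_0^\infty\eta_1\eta_2\cos\theta\,dx .
\]

\begin{proposition}\label{P:energy}
For all $\eta\in\cH^2$, there holds $\langle L\eta,\eta\rangle\le C\langle\eta,\eta\rangle$.
\end{proposition}

\begin{proof}
We may assume that $\eta\in C_c^\infty(0,\infty)$. The term $F$ is bounded and the term $bY$ is handled by an integration by parts, so we consider $N$. Let $s$ be the arclength, $\tau=z_s=e^{i\theta}$, and $\xi=\eta\cos\theta$. Then $\langle\eta,\eta\rangle=\int\xi^2ds$ and
\[
\frac1\pi\int\vartheta k\,(\eta-\eta')\,dx'=V\xi+\frac1\pi\int\vartheta k\,(\xi-\xi')\,ds',
\]
where $V=\frac1\pi\int\vartheta k\,(1/\cos\theta-1/\cos\theta')\,dx'$. The function $V_s=\cos\theta\,N(1/\cos\theta)$ is bounded by Lemma \ref{L:ker}. Integrating by parts twice, we get
\begin{equation}\label{ibp}
\langle N\eta,\eta\rangle=\frac12\int V_s\,\xi^2ds+\frac1{2\pi}\iint\partial_s(\vartheta k)\,(\xi-\xi')^2\,ds\,ds'.
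\end{equation}
There is no term on the diagonal, because $k(\xi-\xi')^2$ vanishes there.

Set $m=\eps/\ell^2$. We have $|k\,\partial_s\vartheta|\les m$. The part of $\vartheta\,\partial_sk$ which is symmetric in $(s,s')$ is $-\vartheta S/2$, where
\[
S=\RE\frac{\tau+\tau'}{(z-z')^2}+\RE\frac{\tau+\overline{\tau'}}{(z+\overline{z'})^2}.
\]
We claim that $S\ge-Cm$ for $|h|\le2$. Let $\theta_*=(\theta+\theta')/2$. Since $|\theta_{ss}|+\theta_s^2\les m$, both $(\tau+\tau')/2$ and $(z-z')/(s-s')$ are equal to $e^{i\theta_*}+O(m|s-s'|^2)$. The second quantity is bounded away from $0$ by \eqref{chord}. Therefore
\[
\RE\frac{\tau+\tau'}{(z-z')^2}=\frac{2\cos\theta_*}{|s-s'|^2}+O(m).
\]
Because the interface is a graph, $|\theta_*|<\pi/2$ and so $|\tau+\overline{\tau'}|=2\cos\theta_*$. Hence
\[
\frac{|\tau+\overline{\tau'}|}{|z+\overline{z'}|^2}\le\frac{2\cos\theta_*}{|z-z'|^2}=\frac{2\cos\theta_*}{|s-s'|^2}+O(m),
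\]
which proves the claim. The double integral in \eqref{ibp} is thus at most
\[
C\iint_{|h|\le2}m\,(\xi^2+\xi'^2)\,ds\,ds'\les\int\frac\eps\ell\,\xi^2ds\les\langle\eta,\eta\rangle .\qedhere
\]
\end{proof}

For first commutators, Lemma \ref{L:crude} loses too much. The next result replaces it.

\begin{proposition}\label{P:comm}
If $|\alpha|=1$ and $\eta\in\cH^2$, then
\[
\|L^{(\alpha)}\eta\|_{\cH^0}\les\|L\eta\|_{\cH^0}+\|\eta\|_{\cH^1}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to Poisson kernels.} Let $u=Y\eta$. Up to terms bounded by $\|\eta\|_{\cH^1}$, the functions $L\eta$ and $L^{(\alpha)}\eta$ are equal to
\[
\int\kappa\,(u-u')\,dh\quad\text{and}\quad\int\Gamma^\alpha\kappa\,(u-u')\,dh .
\]
We may discard any part of these kernels which gives a bounded operator on $\cH^0$. This applies to kernels which are $O(|h|^{-\beta})$. It also applies to $\kappa_-$ and $\Gamma^\alpha\kappa_-$. Indeed, by \eqref{kappa} they have the form $c(x)\vartheta(h)/h+O(1)$ with $c$ bounded, and the Hilbert transform is bounded on $L^2$.

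The kernels $\kappa_+$ and $\Gamma^\alpha\kappa_+$ are bounded when $|h|\ge1$ or $x\gtrsim1$. For $|h|\le1$ and $x\le1/R$ we have $|a_0|\approx1$. Freezing $e^h$ and $a$ at $h=0$ in \eqref{kappa} gives
\[
\kappa_+=\frac{P_\lambda(h)}{\ell|a_0|}+\cO\Big(\frac{\eps|h|}{\ell(\eps^2+h^2)}\Big),\qquad P_\lambda(h)=\frac{\lambda}{\pi(\lambda^2+h^2)},\quad\lambda=\frac{2\eps}{|a_0|}.
\]
The error is $\cO(|h|^{-\beta})$. The derivative $\Gamma^\alpha$ of the main term is a combination, with bounded coefficients, of $P_\lambda/\ell$ and $Q_\lambda/\ell$, where $Q_\lambda=\lambda\partial_\lambda P_\lambda$.

\emph{Step 2: a local inequality.} We work in the variable $\sigma$. Let $J$ be an interval of length $1$, and let $J_1,J_2$ be its neighborhoods of radius $1$ and $2$. Assume that $x\le1/R$ on $J_1$. On $J_2$ the functions $\eps$ and $\ell$ are comparable to constants, which we denote by the same letters. Let $g=u\mathbf 1_{J_2}$. We claim that
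\begin{equation}\label{local}
\|(Q_{\lambda(\sigma)}*g)(\sigma)\|_{L^2(J)}\les\|(g-P_{\lambda(\sigma)}*g)(\sigma)\|_{L^2(J_1)}+\eps^\beta\|g\|_{L^2}.
\end{equation}
Let $T$ have Fourier transform $-|\xi|/(e^{|\xi|}-1)$, and set $T_\lambda=\lambda^{-1}T(\cdot/\lambda)$. This transform is integrable and its second derivative is a finite measure, so $|T_\lambda|\les P_\lambda\approx P_\eps$. For each constant $\lambda$ we have $Q_\lambda=T_\lambda-T_\lambda*P_\lambda$. Hence
\[
(Q_{\lambda(\sigma)}*g)(\sigma)=\int T_{\lambda(\sigma)}(\sigma-\sigma')\,(g-P_{\lambda(\sigma)}*g)(\sigma')\,d\sigma'.
\]
For $\sigma\in J$, the region $\sigma'\notin J_1$ contributes $O(\eps\|g\|_{L^2})$. For $\sigma'\in J_1$ we replace $P_{\lambda(\sigma)}$ by $P_{\lambda(\sigma')}$, using $|P_{\lambda(\sigma)}-P_{\lambda(\sigma')}|\les|\sigma-\sigma'|P_\eps$. Since $\int_{-2}^2|h|P_\eps(h)\,dh\les\eps^\beta$, Young's inequality gives \eqref{local}.

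\emph{Step 3: summation.} We have $\int P_\lambda=1$ and $\int Q_\lambda=0$. So, up to errors $O(\eps\|g\|_{L^2})$ in $L^2(J_1)$,
\[
\int_{-1}^1P_\lambda\,(u-u')\,dh=g-P_\lambda*g,\qquad\int_{-1}^1Q_\lambda\,(u-u')\,dh=-Q_\lambda*g .
\]
Divide \eqref{local} by $\ell$ and use $\eps^\beta/\ell\les1$. Summing the squares over disjoint intervals $J$, with the weight of $\cH^0$, completes the proof.
\end{proof}

\section{Proof of the main results}\label{S3}

\subsection{Persistence of thin points}
We prove Theorem \ref{T1}. Let $0<\rho\le1$. The field $W_\rho$ is continuous in $t$. It is globally Lipschitz in $z$, because $\mu(B(z,R))\le2R$. So we can solve
\[
\dot z_\rho=W_\rho(t,z_\rho)-e_2,\qquad z_\rho(0)=z_0 .
\]
Fix a smooth function $\varphi$ with $\mathbf 1_{B_1}\le\varphi\le\mathbf 1_{B_2}$, and set
\[
A(t,r)=\frac1{r^3\omega(r)}\int\chi(t,z)\,\varphi\Big(\frac{z-z_\rho(t)}r\Big)dz,\qquad Q(t)=\frac\pi{\omega(1)}+\max_{\rho\le r\le1}A(t,r).
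\]
The function $Q$ is continuous, and $Q(0)$ is bounded in terms of $C_0$ and $\omega$. Lemma \ref{L:thin} applies at time $t$, with the origin at $z_\rho(t)$ and with $Q=Q(t)$. By \eqref{mass} and \eqref{thin1}, for $\rho\le r\le1$,
\[
|\partial_tA(t,r)|\les\frac1{r^4\omega(r)}\int_{\Omega(t)\cap B(z_\rho,2r)}|W(t,z)-W_\rho(t,z_\rho)|\,dz\les Q(t)^2 .
\]
Hence $Q(t)\le Q(0)+C|\int_0^tQ^2|$. It follows that there is $T>0$, depending only on $C_0$ and $\omega$, such that
\[
\frac1{2C_0}\le A(t,r)\le2Q(0)\qquad\text{for }t\in I\cap[-T,T],\ \rho\le r\le1 .
\]
By Lemma \ref{L:thin}, $|\dot z_\rho|\les Q(0)+\|f\|_{L^\infty}+|z_\rho|$. So a sequence of curves $z_\rho$, with $\rho\to0$, converges uniformly to a Lipschitz curve $z$. The bounds on $A$ pass to the limit for every $r\in(0,1]$. Since $\omega$ is doubling, they prove the theorem.

The first bound in \eqref{thin1} and the continuity of $W_r$ show that $W_\rho(t,z_\rho)\to W_0(t,z)$. Therefore
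\begin{equation}\label{tip}
\dot z=W_0(t,z)-e_2 .
\end{equation}

\subsection{The flow at the tip}\label{S:shear}
We prove Theorem \ref{T2}. Let $z(t)$ be the curve just constructed, with $z_0=(0,f_0(0))$. Let $\cS(t)$ be the matrix of Lemma \ref{L:thin} with the origin at $z(t)$. The integral defining it converges uniformly, so $\cS$ is continuous. Let $\dot M=\cS M$ with $M(0)=\mathrm{Id}$. Consider the measures
\[
m_r(t)=\frac{\chi(t,z(t)+r\zeta)}{r\omega(r)}\,d\zeta .
\]
They are locally bounded, uniformly in $r$ and $t$. If $\varphi\in C_c^\infty(\R^2)$, then \eqref{mass}, \eqref{tip} and \eqref{thin2} give
\[
\frac d{dt}\int\varphi\big(M(t)^{-1}\zeta\big)\,dm_r(t)\longrightarrow0\quad\text{as }r\to0,
\]
uniformly in $t$. Choose a sequence $r\to0$ along which $m_r(0)$ converges weakly to a measure $m$. Then $m_r(t)$ converges to the image $m(t)$ of $m$ under $M(t)$.

By the assumption on $f_0$, the measure $m$ is nonzero and supported in the vertical axis. Thus $m(t)$ is nonzero and supported in the line $\R M(t)e_2$. On the other hand $\partial_ym(t)\le0$, because $\Omega(t)$ is a subgraph. So the support of $m(t)$ contains a vertical half-line, and $M(t)e_2$ is vertical for all small $t$. This implies $\cS_{12}(t)=0$. At $t=0$ this is \eqref{shear}.

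In the setting of Remark \ref{R:amp}, the whole family $m_r(0)$ converges to the measure $2(|y|/c_0)^{1/\gamma}dy$ on the negative vertical axis. By symmetry $M=\mathrm{diag}(\lambda^{-1},\lambda)$, where $\dot\lambda=\cS_{22}\lambda$. So $m(t)$ has the same form as $m$, with $c_0$ replaced by $c=c_0\lambda^{1+\gamma}$. Near the tip, the width of the cusp is a monotone function of the depth. Weak convergence therefore gives the pointwise asymptotics stated in the remark.

\subsection{Approximate systems and uniform estimates}
We turn to Theorem \ref{T3} and first solve the linearized equation. Let $\cX$ be the closed subspace of $C^\infty([0,T_0];X^\gamma)$ consisting of the functions which vanish to infinite order at $t=0$.

\begin{proposition}\label{P:lin}
There is an integer $d\ge4$, depending only on $\gamma$, with the following property. Let $f$ be admissible with $\|f\|_d\le R$. For each $g\in\cX$ there is a unique $\eta\in\cX$ such that $\partial_t\eta-L_f\eta=g$, and
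\[
\|\eta\|_n\les\|g\|_{n+d}+\|f\|_{n+d}\|g\|_d\qquad\text{for all }n\ge0 .
\]
\end{proposition}

\begin{proof}
Since $|\Gamma^\alpha g|\les(1+x)^{-1}\|g\|_{|\alpha|}$, we have $\|\Gamma^\alpha g\|_{\cH^0}\les\|g\|_{|\alpha|}$. In particular $X^\gamma\subset\cH^2$, and uniqueness follows from Proposition \ref{P:energy}.

\emph{Step 1: approximate systems.} For $0<\nu\le1$, consider
\[
\partial_t\eta-L\eta-\nu Y^2\eta=g,\qquad\eta|_{t=0}=0 .
\]
In the variable $\sigma$ this is a perturbed heat equation. By Lemma \ref{L:crude}, on each $\cH^j$ the operator $L(t)$ is relatively bounded with respect to $Y^2$, with relative bound $0$, and it depends smoothly on $t$. The source $g$ vanishes to infinite order at $t=0$. Standard linear parabolic theory therefore gives a solution in $C^\infty([0,T_0];\cH^j)$ for all $j$, which also vanishes to infinite order at $t=0$.

\emph{Step 2: uniform estimates.} Set
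\[
E_n^2=\sum_{|\alpha|\le n}\langle\Gamma^\alpha\eta,\Gamma^\alpha\eta\rangle,\quad D_n^2=\sum_{|\alpha|\le n}\langle Y\Gamma^\alpha\eta,Y\Gamma^\alpha\eta\rangle,\quad A_i=1+\|f\|_{i+4}.
\]
We have $A_0\les1$, and $A_iA_j\les A_{i+j}$ by interpolation. For $|\alpha|\le n$,
\begin{equation}\label{commuted}
(\partial_t-L-\nu Y^2)\Gamma^\alpha\eta=\Gamma^\alpha g+\sum_{0<\alpha_1\le\alpha}\binom\alpha{\alpha_1}L^{(\alpha_1)}\Gamma^{\alpha-\alpha_1}\eta .
\end{equation}
By Lemma \ref{L:crude}, a term with $|\alpha_1|=i+2\ge2$ is $\les A_iE_{n-i}$ in $\cH^0$. By Proposition \ref{P:comm}, a term with $|\alpha_1|=1$ is $\les\|L\Gamma^{\alpha_2}\eta\|_{\cH^0}+E_n$, where $|\alpha_2|\le n-1$. We express $L\Gamma^{\alpha_2}\eta$ by means of \eqref{commuted} with $\alpha=\alpha_2$, and apply Lemma \ref{L:crude} to the commutators. This gives
\[
\|L\Gamma^{\alpha_2}\eta\|_{\cH^0}\les\nu D_n+\|g\|_n+\sum_{i=0}^nA_iE_{n-i}.
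\]
Now take the scalar product of \eqref{commuted} with $\Gamma^\alpha\eta$. Using Proposition \ref{P:energy} and the bound $\cos\theta=\cO(\eps)$, we obtain
\[
\frac12\frac d{dt}E_n^2+\nu D_n^2\le CE_n\Big(E_n+\nu D_n+\|g\|_n+\sum_{i=1}^nA_iE_{n-i}\Big).
\]
The term $\nu D_nE_n$ is absorbed by Young's inequality. Gronwall's lemma, induction on $n$ and interpolation yield
\begin{equation}\label{En}
\sup_tE_n\les\sum_{i=0}^nA_i\|g\|_{n-i}\les\|g\|_n+A_n\|g\|_0,
\end{equation}
uniformly in $\nu$. A weak limit as $\nu\to0$ solves $\partial_t\eta-L\eta=g$, satisfies \eqref{En}, and vanishes to infinite order at $t=0$.

\emph{Step 3: recovering the weight.} Let $u=Y\eta$. The Sobolev embedding in $\sigma$ gives $|\Gamma^\alpha u|\les(x\eps)^{-1/2}E_{|\alpha|+2}$. Hence $|u|_{n,\tilde w_p}\les\sup_tE_{n+2}$ for $p=\gamma/2-1>-1$. By Lemma \ref{L:gain},
\[
(\partial_t-bY-b-2Yb)\,u=q,\qquad q:=Gu+Yg,
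\]
where $Yb$ acts by multiplication. The characteristics of $\partial_t-bY$ have bounded speed in $\sigma$, so each weight $w=w_{p_+}$ varies by a bounded factor along them. Along each characteristic, the functions $\Gamma^\alpha u$, $|\alpha|\le n$, solve a linear system of ordinary differential equations with zero data. The induction used for \eqref{En} gives
\[
|u|_{n,w}\les|q|_{n,w}+A_n|q|_{0,w}.
\]
Combining this with Lemma \ref{L:gain}, we get for $-1<p\le\gamma$
\[
|u|_{n,w_{p_+}}\les|u|_{n+2,\tilde w_p}+\|g\|_n+A_n\big(|u|_{2,\tilde w_p}+\|g\|_0\big).
\]
Since $w_{p_+}\le\tilde w_{p_+}$, this estimate can be iterated. After a number of steps depending only on $\gamma$, we reach the weight $w_\gamma$. Finally, $\eta$ tends to $0$ at infinity by the Sobolev embedding, so $\eta\in\cX$.
\end{proof}

\subsection{Existence}
We use the Nash--Moser theorem in the following form, which is a special case of the theorem of \L ojasiewicz and Zehnder \cite{LZ}.

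\begin{theorem}\label{NM}
Let $\cX$ be a Fr\'echet space defined by increasing norms $\|\cdot\|_n$. Assume that there are linear maps $S_\theta\colon\cX\to\cX$, $\theta\ge1$, such that
\[
\|S_\theta u\|_n\les\theta^{n-j}\|u\|_j,\qquad\|u-S_\theta u\|_j\les\theta^{j-n}\|u\|_n\qquad(j\le n).
\]
Let $\Phi$ be a continuous, G\^ateaux differentiable map from $U=\{\|u\|_d<r\}$ to $\cX$, such that $D\Phi(u)$ has a linear right inverse $\Lambda(u)$ for all $u\in U$. Assume that, for all $n$, all $u\in U$ and all $v\in\cX$,
\begin{gather*}
\|\Phi(u)\|_n\les\|u\|_{n+d},\\
\|D\Phi(u)v\|_n+\|\Lambda(u)v\|_n\les\|v\|_{n+d}+\|u\|_{n+d}\|v\|_d,\\
\|\Phi(u+v)-\Phi(u)-D\Phi(u)v\|_n\les\|v\|_{n+d}\|v\|_d+\|u\|_{n+d}\|v\|_d^2,
\end{gather*}
the last bound being required when $u+v\in U$. Then $\Phi(U)$ is a neighborhood of $0$.
\end{theorem}

Our space $\cX$ has such smoothing operators. Indeed, the map $\eta\mapsto Y\eta/w_\gamma$ identifies it with the space of smooth functions of $(t,\sigma)\in(-\infty,T_0]\times\R$ which are bounded with all their derivatives and vanish for $t\le0$. On this space, convolve with $\theta^2\varphi(\theta\,\cdot)$, where $\varphi$ is a Schwartz function supported in $\{t\ge0\}$, with integral $1$ and vanishing moments of all positive orders.

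Let $f_0\in X^\gamma$ have a cusp. Every smooth curve in $X^\gamma$ starting at $f_0$ is admissible on a short interval, for some $R$. By \eqref{mean}, the Taylor polynomial of order $j$ of $\cM(f)$ at $t=0$ depends only on that of $f$. So the equation determines successively all the derivatives $\partial_t^jf(0)$, and they belong to $X^\gamma$ by Proposition \ref{P:tame}. Borel's lemma gives $T_0>0$ and an admissible function $f^a$ such that
\[
f^a(0)=f_0,\qquad e:=\partial_tf^a-\cM(f^a)\in\cX .
\]
After increasing $R$, the function $f^a+\eta$ satisfies the assumptions of Proposition \ref{P:lin} whenever $\|\eta\|_d$ is small. For such $\eta\in\cX$, set
\[
\Phi(\eta)=\partial_t\eta-\cM(f^a+\eta)+\cM(f^a).
\]
By \eqref{mean}, $\Phi$ takes its values in $\cX$. Propositions \ref{P:tame} and \ref{P:lin} give the assumptions of Theorem \ref{NM}.

Let $\zeta\in C_c^\infty(\R)$ be equal to $1$ on $[0,1]$. Since $e$ vanishes to infinite order at $t=0$, the function $\zeta(t/T)e$ tends to $0$ in $\cX$ as $T\to0$. For small $T$ we can therefore solve $\Phi(\eta)=-\zeta(t/T)e$. Then $f=f^a+\eta$ has a cusp at each time and solves $\partial_tf=\cM(f)$ on $[0,T]$.

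It remains to check that $f$ is a graph solution. Since $f$ is smooth and solves \eqref{muskat} for $x\ne0$, equation \eqref{mass} holds away from the tip $z(t)=(0,f(t,0))$. Cutting off a test function on $B(z(t),r)$ produces an error bounded by $Cr^{-1}\sup_t\int_{B(z(t),r)}(1+|W|)$. This is $O(r\log(1/r))$, because $\mu(B(z,R))\le2R$. So \eqref{mass} holds everywhere.

\subsection{Uniqueness}
Let $f_1,f_2$ be two solutions as in Theorem \ref{T3}, with the same datum. They have the same Taylor series at $t=0$, so $\eta=f_2-f_1$ vanishes to infinite order there. On a short interval, the segment joining $f_1$ to $f_2$ is admissible for some $R$. We have
\[
\partial_t\eta-L_{f_1}\eta=g:=\cM(f_1+\eta)-\cM(f_1)-L_{f_1}\eta .
\]
Take all norms over $[0,\tau]$, with $\tau$ small. Proposition \ref{P:lin} and \eqref{quad} give
\[
\|\eta\|_0\le C\|g\|_d\le C\|\eta\|_{d+3}^2\le C\|\eta\|_0\|\eta\|_{2d+6}.
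\]
The constants depend on $f_1$ and $f_2$ but not on $\tau$. Indeed, the first two bounds need no interpolation once the constants may depend on high norms of $f_1$ and $f_2$. The third is the interpolation inequality on $(-\infty,\tau]\times\R$.

Since $\|\eta\|_{2d+6}\to0$ as $\tau\to0$, we get $\eta=0$ on some interval $[0,\tau]$. The same argument applies from any time at which the solutions agree, so $f_1=f_2$. This completes the proof of Theorem \ref{T3}.

\subsection{Exponents at or above one half}
We prove Theorem \ref{T4}. Suppose that $f$ is such a solution. Replacing $f$ by $-f$ if necessary, we may assume that it is decreasing on a small interval $(0,x_0]$. Set $q=1/\gamma\in(1,2]$ and $y=f(t,0)-f(t,x)$. On $(0,x_0]$ we have, uniformly in $t$,
\[
x\approx y^q,\qquad dx=m(y)\,dy,\qquad m\approx y^{q-1},\qquad|\partial_ym|\les y^{q-2}.
\]
Using $\arctan r+\arctan(1/r)=\frac\pi2\operatorname{sgn}r$ in \eqref{psi}, we find for $x<x_0$
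\[
U(x):=\frac{\psi(x)}x=-1-\frac1{\pi x}\int_{-x}^xJ(\xi,y)\,d\xi,
\]
where
\[
J(\xi,y)=\int_0^\infty\frac{y'-y}{(x'-\xi)^2+(y'-y)^2}\,dx' .
\]
We estimate $J(\xi,y)-J(0,0)$ as $x\to0$. The region $x'>x_0$ contributes $O(y)$. If $x'\le x_0$ and $y'\notin[y/2,2y]$, the difference of the two integrands is
\[
\frac y{y'(y'-y)}\Big(1+O\big(\max(y,y')^{2q-2}\big)\Big).
\]
If $y'\in[y/2,2y]$, replacing $x'-\xi$ by $x-\xi$ changes the integrand of $J(\xi,y)$ by $O\big(y^{q-1}(x-\xi+|y'-y|)^{-1}\big)$. The effect on $U$ is $O(y^{2q-2}\log(1/y))=o(y^{q-1})$. The new integrand is odd in $y'-y$. By the bound on $\partial_ym$, this region contributes $O(y^{q-1})$ to $U$.

Set $U(0)=-1-\frac2\pi J(0,0)$. If $\gamma=1/2$ and $x_0$ is small, these estimates give, uniformly in $t$,
\[
U(0)-U(x)\gtrsim y\log(1/y)\approx x^{1/2}\log(1/x).
\]
If $\gamma>1/2$, they give $|U(x)-U(0)|\les m(y)\approx x^{1-\gamma}$ uniformly in $t$. In this case $y^{1-q}m(y)$ has a limit for each $t$. The substitution $y'=ys$ and dominated convergence, together with the oddness near $s=1$, then give
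\[
\frac{U(x)-U(0)}{m(y)}\longrightarrow-\frac2\pi\pv\int_0^\infty\frac{s^{q-2}}{s-1}\,ds=2\cot(\pi q).
\]
This limit is nonzero because $q\ne3/2$. In both cases,
\[
x^{-\gamma}\Big|\int_0^T\big(U(x)-U(0)\big)dt\Big|\longrightarrow\infty\qquad\text{as }x\to0 .
\]
On the other hand, integrating $\partial_tf=\partial_x(xU)$ gives
\[
\int_0^TU(x)\,dt=\frac1x\int_0^x\big(f(T,\xi)-f(0,\xi)\big)d\xi .
\]
The right-hand side differs from its limit at $x=0$ by $O(x^\gamma)$. This contradiction proves Theorem \ref{T4}.

\begin{thebibliography}{99}

\bibitem{AMW} H.~Abels, B.-V.~Matioc and C.~Walker, Well-posedness of the gravity-driven Muskat problem in the critical Besov space $B^{1+1/p}_{p,1}(\R)$, arXiv:2612.15014.

\bibitem{APW} S.~Agrawal, N.~Patel and S.~Wu, Rigidity of acute angled corners for one phase Muskat interfaces, \emph{Adv. Math.} 412 (2023); arXiv:2111.09291.

\bibitem{AK} T.~Alazard and H.~Koch, The Hele-Shaw semi-flow, arXiv:2312.13678.

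\bibitem{AN1} T.~Alazard and Q.-H.~Nguyen, On the Cauchy problem for the Muskat equation with non-Lipschitz initial data, \emph{Comm. Partial Differential Equations} 46 (2021); arXiv:2009.04343.

\bibitem{AN2} T.~Alazard and Q.-H.~Nguyen, Endpoint Sobolev theory for the Muskat equation, \emph{Comm. Math. Phys.} 397 (2023).

\bibitem{BV} B.~V.~Bazaliy and N.~Vasylyeva, The two-phase Hele-Shaw problem with a nonregular initial interface and without surface tension, \emph{J. Math. Phys. Anal. Geom.} 10 (2014).

\bibitem{Cam} S.~Cameron, Global well-posedness for the two-dimensional Muskat problem with slope less than 1, \emph{Anal. PDE} 12 (2019).

\bibitem{CCFGL} \'A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo and M.~L\'opez-Fern\'andez, Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves, \emph{Ann. of Math.} 175 (2012).

\bibitem{CNX} K.~Chen, Q.-H.~Nguyen and Y.~Xu, The Muskat problem with $C^1$ data, \emph{Trans. Amer. Math. Soc.} 375 (2022).

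\bibitem{CGSV} P.~Constantin, F.~Gancedo, R.~Shvydkoy and V.~Vicol, Global regularity for 2D Muskat equations with finite slope, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017).

\bibitem{CG} D.~C\'ordoba and F.~Gancedo, Contour dynamics of incompressible 3-D fluids in a porous medium with different densities, \emph{Comm. Math. Phys.} 273 (2007).

\bibitem{CS} D.~Coutand and S.~Shkoller, Well-posedness in smooth function spaces for moving-boundary 1-D compressible Euler equations in physical vacuum, \emph{Comm. Pure Appl. Math.} 64 (2011).

\bibitem{Dan} R.~Danchin, \'Evolution d'une singularit\'e de type cusp dans une poche de tourbillon, \emph{Rev. Mat. Iberoamericana} 16 (2000).

\bibitem{DLL} F.~Deng, Z.~Lei and F.~Lin, On the two-dimensional Muskat problem with monotone large initial data, \emph{Comm. Pure Appl. Math.} 70 (2017).

\bibitem{GGHP} E.~Garc\'ia-Ju\'arez, J.~G\'omez-Serrano, S.~V.~Haziot and B.~Pausader, Desingularization of small moving corners for the Muskat equation, \emph{Ann. PDE} 10 (2024); arXiv:2305.05046.

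\bibitem{GHM} P.~Germain, B.~Harrop-Griffiths and J.~L.~Marzuola, Existence and uniqueness of solutions for a quasilinear KdV equation with degenerate dispersion, \emph{Comm. Pure Appl. Math.} 72 (2019).

\bibitem{JO} I.-J.~Jeong and S.-J.~Oh, Illposedness for dispersive equations: degenerate dispersion and Takeuchi--Mizohata condition, arXiv:2308.15408.

\bibitem{KLV} J.~R.~King, A.~A.~Lacey and J.~L.~V\'azquez, Persistence of corners in free boundaries in Hele-Shaw flow, \emph{European J. Appl. Math.} 6 (1995).

\bibitem{LZ} S.~\L ojasiewicz, Jr. and E.~Zehnder, An inverse function theorem in Fr\'echet-spaces, \emph{J. Funct. Anal.} 33 (1979), 165--174.

\bibitem{XCCHN} Y.~Xu, S.~Cameron, K.~Chen, R.~Hu and Q.-H.~Nguyen, The Muskat problem with a large slope, arXiv:2411.01501.

\bibitem{Z} A.~Zlato\v s, The 2D Muskat problem II: stable regime small data singularity on the half-plane, arXiv:2401.14660.

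\end{thebibliography}

\end{document}
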